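\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{rk}[equation]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\uE}{\underline E}
\DeclareMathOperator{\Fcd}{\mathfrak{F}cd}
\DeclareMathOperator{\Gcd}{Gcd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Groups of type $\Phi$ and cohomology relative to finite subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
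There is a two-generator group $G$ such that every $\bZ G$-module that is
projective over the finite subgroups has projective dimension at most three,
and yet the cohomological dimension of $G$ relative to its finite subgroups
is infinite. In particular, Talelli's conjecture that a group of type $\Phi$
has a finite dimensional classifying space for proper actions is false, and
it remains false if the space is replaced by a relative projective
resolution. We also show that the Gorenstein and the relative cohomological
dimensions of a group can be finite and arbitrarily far apart.
\end{abstract}

\maketitle

\section{Introduction}

A group has a finite dimensional Eilenberg--Mac\,Lane space exactly when its
cohomological dimension is finite. For the classifying space for proper
actions $\uE G$, several conditions on $\bZ G$-modules have been put forward
to play the same role. Nucinkis~\cite{N1,N2} proposed the finiteness of
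$\Fcd G$, the cohomological dimension relative to the family $\fF$ of finite
subgroups. Talelli~\cite{T} proposed that $G$ be of \emph{type $\Phi$},
meaning that a $\bZ G$-module has finite projective dimension as soon as its
restrictions to the finite subgroups do. Bahlekeh, Dembegioti and
Talelli~\cite{BDT} proposed the finiteness of the Gorenstein cohomological
dimension $\Gcd G$. There are implications
\[
\text{finite dimensional }\uE G\ \Longrightarrow\ \Fcd G<\infty\
\Longrightarrow\ \text{type }\Phi\ \Longrightarrow\ \Gcd G<\infty ,
\]
and each of the last three conditions was conjectured to imply the first.
This is known for groups in Kropholler's hierarchy with a bound on the orders
of the finite subgroups, by Kropholler and Mislin~\cite{KM}, and for countable
elementary amenable groups, by Flores and Nucinkis~\cite{FN}. Talelli's
conjecture is recorded as open in the recent paper of G\'omez and
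Pol~\cite{GP}. The weaker, purely algebraic question of whether
$\Gcd G<\infty$ implies $\Fcd G<\infty$ is raised by Gandini~\cite{Ga}.

Our main theorem is Theorem~\ref{thm:main}, which says that the middle
implication cannot be reversed: there is a two-generator group of type $\Phi$
with $\Gcd G\le 3$ and $\Fcd G=\infty$. This disproves the conjectures of
\cite{T} and \cite{BDT}, and answers Gandini's question in the negative. It
has no bearing on the converse of the first implication.

The proof has two independent parts. The first concerns the groups
$G=F/[R,R]R^p$, where $F$ is free and $R$ is normal in $F$. We show that
such a group is of type $\Phi$ at the prime $p$, whatever $F/R$ may be. The
second part uses a tower of right-angled Coxeter groups to produce a group
$F/R$ that has small homological dimension away from the prime $2$, and whose
finite subgroups force $\Fcd G$ to be infinite. As an application of the
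first part, we find groups with a finite dimensional $\uE G$ for which
$\Fcd G-\Gcd G$ is as large as we please.

The application should be compared with two earlier papers.
Mart\'{\i}nez-P\'erez and Nucinkis~\cite{MN} proved that $\Fcd G$ is the
virtual cohomological dimension when $G$ is virtually torsion-free. The main
theorem of St.~John-Green~\cite{SJG} asserts that $\Gcd G=\Fcd G$ for every
group with $\Fcd G<\infty$. Theorem~\ref{thm:gap} shows that this assertion
needs a further hypothesis. Our examples have finite subgroups of unbounded
order.

Several ingredients are adapted from other work. Groups in which every proper
subset of a generating set generates a finite subgroup were used to obstruct
low dimensional actions by Serre~\cite{Se} and by Arzhantseva et
al.~\cite{ABJLMS}. The exact sequences in Lemma~\ref{lem:flat} are those
underlying Gruenberg's resolution~\cite{Gr}. Mapping a group to a Coxeter
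group on the walls of a finite cover is an idea of Haglund and
Wise~\cite{HW}. We use it to obtain an elementary substitute, involving only
indices that are powers of two, for the quotients of Agol, Groves and
Manning~\cite[Appendix]{A} in which a given subgroup becomes finite.

\section{Preliminaries}\label{sec:prelim}

An exact sequence of $\bZ G$-modules is \emph{$\fF$-split} if it splits over
every finite subgroup. A module is \emph{$\fF$-projective} if it is a summand
of a direct sum of modules induced from finite subgroups. By definition,
$\Fcd G$ is the least length of an $\fF$-split resolution of $\bZ$ by
$\fF$-projective modules. Any two such resolutions are chain homotopy
equivalent. They restrict to resolutions of the same kind over any subgroup
$H$, so that $\Fcd H\le\Fcd G$. See \cite{N1,N2}.

Let $X(G)$ be the order complex of the poset of nonempty finite subsets of
$G$, with $G$ acting by left multiplication. The stabilisers are finite. If
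$A$ is a finite subgroup, then the inclusions $Y\subseteq Y\cup A\supseteq A$
define an $A$-equivariant contraction of $X(G)$. So $C_*(X(G))$ is an
$\fF$-split resolution of $\bZ$ by $\fF$-projective modules, and we have the
following.

\begin{lemma}\label{lem:short}
If $\Fcd G\le n$, then $C_*(X(G))$ is chain homotopy equivalent to a complex
of $\bZ G$-modules concentrated in degrees $0,\dots,n$. \qed
\end{lemma}

This gives our lower bound for the relative dimension.

\begin{lemma}\label{lem:simplex}
Let $H$ be a group, let $r\ge2$, and let $\pi\colon H\to V=(\bZ/2)^r$ be a
homomorphism taking elements $g_1,\dots,g_r$ to a basis. Suppose that every
proper subset of $\{g_1,\dots,g_r\}$ generates a finite subgroup, and that no
finite subgroup of $H$ maps onto $V$. Then $\Fcd H\ge r-1$.
\end{lemma}

\begin{proof}
Let $X=X(H)$, and let $X^s$ be the subcomplex of simplices $\sigma$ whose
stabiliser $H_\sigma$ has nonzero image in $V$. With $I_H$ the augmentation
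ideal, define an additive functor on $\bZ H$-modules by
\[
T(M)=M\Big/\Bigl(2M+I_HM+\sum_{\pi(g)\ne0}M^g\Bigr).
\]
If $M=\bZ\Omega$ is a permutation module, then $M^g$ is spanned by the sums of
the finite $\langle g\rangle$-orbits. An orbit of even length contributes
nothing modulo $2M+I_HM$. A point lies in an orbit of odd length for some $g$
with $\pi(g)\ne0$ if and only if its stabiliser has nonzero image in $V$.
Hence
\[
T(C_*(X))=C_*(X/H,X^s/H;\bF_2).
\]
By Lemma~\ref{lem:short}, it suffices to show that this complex has homology
in degree $r-1$.

Let $\cV$ be the poset of proper subspaces of $V$, and $\cJ$ the poset of
proper subsets of $\{1,\dots,r\}$. Let $\cV_+$ and $\cJ_+$ be obtained by
removing the least elements. Put $H_J=\langle g_i\mid i\in J\rangle$ for
$J\in\cJ$. The map $J\mapsto H_J$ embeds $|\cJ|$ in $X$, and the image of a
simplex $J_0\subset\dots\subset J_m$ has stabiliser $H_{J_0}$. The assignment
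$\sigma\mapsto\pi(H_\sigma)$ takes values in $\cV$, reverses inclusions, and is
constant on $H$-orbits. So it defines an $H$-invariant simplicial map from the
barycentric subdivision of $X$ to $|\cV|$. We obtain maps of pairs
\[
(|\cJ|,|\cJ_+|)\longrightarrow(X/H,X^s/H)\longrightarrow(|\cV|,|\cV_+|).
\]
The composite sends the barycentre of $J_0\subset\dots\subset J_m$ to
$\pi(H_{J_0})$. It is therefore homotopic, as a map of pairs, to the
simplicial embedding $J\mapsto\pi(H_J)$. The first pair is a disc of dimension
$r-1$ with its boundary. Its fundamental class maps to a nonzero relative
cycle, which is not a boundary because $|\cV|$ has dimension $r-1$. So the
middle pair has nonzero homology in degree $r-1$.
\end{proof}

For the rest of this section, let $p$ be a prime, $F$ a countable free group,
and $R$ a normal subgroup of $F$. We write $k=\bF_p$ and
\begin{equation}\label{eq:ext}
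W=F/R,\qquad G=F/[R,R]R^p,\qquad L=R/[R,R]R^p .
\end{equation}
Thus $L$ is an elementary abelian $p$-group, usually infinite, and $G/L=W$.

\begin{lemma}\label{lem:flat}
If $M$ is a $kG$-module that is projective over every finite subgroup of $L$,
then the module of coinvariants $M_L$ has projective dimension at most one over
$kW$, and $H_n(G,M)=0$ for $n\ge2$.
\end{lemma}

\begin{proof}
Since $L$ is the directed union of its finite subgroups, and $\Tor$ commutes
with directed unions of rings, $M$ is flat over $kL$. Hence
$H_n(G,M)\cong H_n(W,M_L)$, and the second assertion follows from the first.

Let $I_R\subseteq kR$ and $I_L\subseteq kL$ be the augmentation ideals, let
$\fr$ be the kernel of $kF\to kW$, and put $N=M_L=M/\fr M$. We claim that
multiplication
\[
\mu\colon\fr\otimes_{kF}N\longrightarrow\fr M/\fr^2M
\]
is bijective. We have $\fr\cong I_R\otimes_{kR}kF$, and $R$ acts trivially on
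$N$, so the source of $\mu$ is $(I_R/I_R^2)\otimes_kN$. The target is
$I_LM/I_L^2M$, which by flatness is
$(I_L/I_L^2)\otimes_{kL}M=(I_L/I_L^2)\otimes_kN$. Under these identifications
$\mu$ is induced by the natural map $I_R/I_R^2\to I_L/I_L^2$. This map is an
isomorphism, as both sides are canonically $L$. The claim follows.

Choose a free $kF$-module $P$ mapping onto $M$, and let $K$ be the kernel of
$P\to N$. Then $K$ is projective, because $kF$ has global dimension at most
one. There are exact sequences of $kW$-modules, with projective middle terms,
\begin{gather*}
0\to K/\fr P\to P/\fr P\to N\to0,\\
0\to\fr P/\fr K\to K/\fr K\to K/\fr P\to0 .
\end{gather*}
The map $P\to M$ takes $K$ into $\fr M$, and so induces a homomorphism
$K/\fr K\to\fr M/\fr^2M$. Its restriction to
$\fr P/\fr K\cong\fr\otimes_{kF}N$ is the isomorphism $\mu$. So the second
sequence splits, $K/\fr P$ is projective, and the first sequence is a
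projective resolution of $N$.
\end{proof}

We use two results from the literature. Over a countable ring, every flat
module has projective dimension at most one~\cite{Si}. For any group $G$, the
module $B(G,\bZ)$ of bounded functions $G\to\bZ$ is free over every finite
subgroup~\cite{KT}, and its projective dimension is an upper bound for
$\Gcd G$~\cite{CK,BDT}. We write $\hd$ for homological dimension.

\begin{theorem}\label{thm:ext}
Let $G$ and $W$ be as in \eqref{eq:ext}.
\begin{enumerate}
\item[(i)] Every $kG$-module that is projective over the finite subgroups of
$G$ has projective dimension at most two.
\item[(ii)] Suppose that $\hd_{\bZ[1/p]}W\le d$, where $d\ge1$. Then every
$\bZ G$-module that is projective over the finite subgroups of $G$ has
projective dimension at most $d+1$. Moreover, $G$ is of type $\Phi$ and
$\Gcd G\le d+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M$ be as in (i). For every $kG$-module $N$, the module $N\otimes_kM$ is
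projective over the finite subgroups. So
$\Tor^{kG}_n(N,M)\cong H_n(G,N\otimes_kM)$ vanishes for $n\ge2$, by
Lemma~\ref{lem:flat}. Thus $M$ has flat dimension at most one, and (i) follows
because $kG$ is countable.

Now let $M$ be as in (ii). It is free over $\bZ$, so for every $\bZ G$-module
$N$ we have
\[
\Tor_n^{\bZ G}(N,M)\cong H_n(G,N\otimes_\bZ M).
\]
If $pN=0$, then $N\otimes_\bZ M=N\otimes_kM/pM$, and this group vanishes for
$n\ge2$ by Lemma~\ref{lem:flat}. By extensions and directed unions, the same
holds whenever $N$ is a $p$-primary torsion group. If $N$ is a
$\bZ[1/p]$-module, then the locally finite $p$-group $L$ has no higher
homology with coefficients in $N\otimes M$. In that case the group is
$H_n(W,(N\otimes M)_L)$, which vanishes for $n>d$. For arbitrary $N$ there are
exact sequences
\[
0\to N'\to N\to N/N'\to0,\qquad 0\to N/N'\to N[1/p]\to N''\to0
\]
in which $N'$ and $N''$ are $p$-primary torsion groups. It follows that
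$\Tor_n^{\bZ G}(N,M)=0$ for $n>d$. So $M$ has flat dimension at most $d$, and
projective dimension at most $d+1$.

Taking $M=B(G,\bZ)$ gives the bound on $\Gcd G$. Finally, suppose that a
$\bZ G$-module has finite projective dimension over every finite subgroup. Its
first syzygy is free over $\bZ$, and is therefore projective over every finite
subgroup~\cite[VI.8]{Br}. So the module has projective dimension at most
$d+2$.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a two-generator group $G$ with the following properties.
\begin{enumerate}
\item[(i)] Every $\bZ G$-module that is projective over the finite subgroups
has projective dimension at most three. The group $G$ is of type $\Phi$, and
$\Gcd G\le3$.
\item[(ii)] $\Fcd G=\infty$. In particular, there is no finite dimensional
model for $\uE G$.
\end{enumerate}
\end{theorem}

In view of Section~\ref{sec:prelim}, the task is to find groups of bounded
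homological dimension over $\bZ[1/2]$ to which Lemma~\ref{lem:simplex} applies
with $r$ arbitrarily large. We first need some facts about right-angled
Coxeter groups, for which \cite{D} is a general reference.

Let $S$ be a finite simple graph, which we identify with its vertex set. The
group $C_S$ is generated by $S$, subject to the relations that each generator
is an involution and that adjacent generators commute. For $T\subseteq S$, the
subgroup generated by $T$ is the group $C_T$ of the induced subgraph, and
killing the other generators defines a retraction onto it. We call $C_T$ a
\emph{special} subgroup, and its conjugates \emph{parabolic} subgroups. An
element is \emph{full} if it lies in no proper parabolic subgroup. We write
$\lk(s)$ for the set of vertices adjacent to $s$, and $\st(s)=\lk(s)\cup\{s\}$.
The graph $S$ is \emph{irreducible} if it has at least two vertices and its
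complementary graph is connected. In that case $\st(s)\ne S$ for all $s$.

A word $s_1\cdots s_n$ is \emph{reduced} if there are no $i<j$ such that
$s_i=s_j$ and all the letters strictly between them lie in $\lk(s_i)$. Any word
can be made reduced by repeatedly deleting such pairs. By a theorem of Tits,
two reduced words for the same element differ by interchanges of consecutive
commuting letters. In particular, reduced words have minimal length. We call a
nonempty word \emph{straight} if all of its positive powers are reduced.

Every subset of a finitely generated Coxeter group lies in a unique smallest
parabolic subgroup, its parabolic closure. We use the theorem of Caprace and
Marquis~\cite[Corollary~H]{CM} that every subgroup $H$ contains an element
whose parabolic closure has finite index in that of $H$. For graph products,
see also~\cite[\S6]{MO}.

\begin{lemma}\label{lem:words}
Let $S$ be irreducible.
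\begin{enumerate}
\item[(i)] If a straight word $u$ is conjugate to an element of $C_T$, then all
of its letters lie in $T$.
\item[(ii)] Every full element is conjugate to a straight word involving every
letter of $S$.
\item[(iii)] A subgroup that lies in no proper parabolic subgroup contains a
full element.
\item[(iv)] Let $u$ be a straight word involving every letter, and let $m\ge1$.
Then no sufficiently long segment of the infinite word $uuu\cdots$ represents a
product of $m$ elements of proper special subgroups.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $u=aba^{-1}$, where $a$ is a word and $b$ is a word in $T$.
The reduced word $u^n$ arises from $ab^na^{-1}$ by deletions and interchanges.
So the number of its letters outside $T$ is bounded independently of $n$.

(ii) Let $u=s_1\cdots s_\ell$ be a shortest word representing a conjugate of
the element. It involves every letter. Extend the sequence $s_i$ periodically,
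and suppose that $s_i=s_j$ with $i<j$ and all the intermediate letters in
$\lk(s_i)$. Then $j-i\le\ell$. If $j-i=\ell$ then $\st(s_i)=S$, while if
$j-i<\ell$ then a cyclic permutation of $u$ can be shortened. Both are
impossible.

(iii) A word in which every letter occurs exactly once is straight, because
$\st(s)\ne S$ for all $s$. By (i), its positive powers are full. So proper
parabolic subgroups have infinite index, and the theorem of Caprace and Marquis
gives the result.

(iv) Take a closed walk in the complementary graph that visits every vertex,
and go round it $m$ times. This gives a sequence of letters made of $m$ blocks,
each involving all of $S$, in which successive letters do not commute. It is a
subsequence of every sufficiently long segment of $uuu\cdots$. Interchanges of
consecutive commuting letters preserve the order of this subsequence, so it
occurs in every reduced word for the same element. On the other hand, a product
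of $m$ elements of proper special subgroups has a reduced word that is a
concatenation of $m$ words, each omitting a letter. The $m-1$ break points
cannot cut all $m$ blocks, and this is a contradiction.
\end{proof}

The next lemma uses a version of the Magnus embedding; compare~\cite{DK}.

\begin{lemma}\label{lem:separate}
Let $Z=C_{T_1}C_{T_2}\cdots C_{T_m}$ be a product of special subgroups of
$C_S$, and let $c\in C_S\setminus Z$. Then there is a homomorphism from $C_S$
to a finite $2$-group under which the image of $c$ is not in the image of $Z$.
\end{lemma}

\begin{proof}
Let $A$ be the graded $\bF_2$-algebra with generators $y_s$ of degree one, for
$s\in S$, and relations $y_s^2=0$ for all $s$ and $y_sy_t=y_ty_s$ for adjacent
$s,t$. A monomial is nonzero exactly when the corresponding word is reduced. So
$A$ has a basis of monomials $y_g$ indexed by the elements $g\in C_S$, and each
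product $y_gy_h$ is either $y_{gh}$ or zero.

Let $n$ be the length of $c$. The assignment $s\mapsto1+y_s$ defines a
homomorphism from $C_S$ to the group of units of $A/A_{>n}$, which is a finite
$2$-group. The image of $c$ is $y_c$ plus terms of lower degree. The image of
$Z$ lies in the span of the $y_g$ with $g\in Z$.
\end{proof}

By a \emph{stage} we mean a triple $(S,Q,D)$, where $S$ is an irreducible
graph, $Q$ is a finite $2$-group acting on $S$ by graph automorphisms, and $D$
is a subgroup of $C_S\rtimes Q$ that maps onto $Q$ and contains a full element
of $C_S$.

\begin{lemma}\label{lem:step}
For every stage $(S,Q,D)$ there are a stage $(S',Q',D')$ and a surjective
homomorphism $\alpha\colon D\to D'$ such that the following hold.
\begin{enumerate}
\item[(a)] For each proper parabolic subgroup $P$ of $C_S$, the group
$\alpha(D\cap P)$ is a finite $2$-group.
\item[(b)] The kernel of $D\to D'\to Q'$ is a proper subgroup of $D\cap C_S$,
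and is contained in $[C_S,C_S]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugating $D$ by an element of $C_S$ does not affect the statement. So by
Lemma~\ref{lem:words}(ii) we may assume that $D$ contains a straight word
$u=s_1\cdots s_\ell$ involving every letter. Extend the sequence $s_i$
periodically to all $i\ge1$.

\medskip\noindent
\emph{The finite quotient.}
By Lemma~\ref{lem:words}(iv), there is a positive multiple $n$ of $\ell$ such
that no element $s_i\cdots s_{i+n-1}$ is a product of six elements of proper
special subgroups. Also, if $i<j$ and $s_i=s_j$, then
$s_i\cdots s_{j-1}\notin C_{\st(s_i)}$. Otherwise this element would commute
with $s_i$, and the reduced word $s_i\cdots s_j$ could be shortened.

For a normal subgroup $N$ of $C_S$, use bars for images in $\bar C=C_S/N$. Let
$B\subseteq\bar C$ be the union of the images of the proper special subgroups,
and put $x_i=\bar s_1\cdots\bar s_{i-1}$. By Lemma~\ref{lem:separate}, we can
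choose $N$ of index a power of two so that
\begin{align}
x_i^{-1}x_{i+n}&\notin B^6&&\text{for all }i,\label{eq:far}\\
x_i^{-1}x_j&\notin\bar C_{\st(s_i)}&&\text{whenever }i<j\le i+n
\text{ and }s_i=s_j.\label{eq:near}
\end{align}
Here $B^6$ is the set of products of six elements of $B$. Indeed, by
periodicity there are only finitely many conditions, and each persists when $N$
is made smaller. For the same reason we may take $N$ to be $Q$-invariant and
contained in $[C_S,C_S]$.

\medskip\noindent
\emph{The graph of walls.}
For $x\in\bar C$ and $s\in S$, write $[x,s]$ for the pair
$(x\bar C_{\st(s)},s)$. Let $\hat S$ be the graph whose vertices are these
pairs, two distinct vertices being adjacent if they can be written as $[x,s]$
and $[y,t]$ with $x^{-1}y\in B$. The finite $2$-group $\hat Q=\bar C\rtimes Q$
acts on this graph by
\[
y\cdot[x,s]=[yx,s],\qquad q\cdot[x,s]=[q(x),q(s)]
\qquad(y\in\bar C,\ q\in Q).
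\]
Each $\bar C_{\st(s)}$ is contained in $B$. So if $[x,s]$ and $[y,t]$ are equal
or adjacent, then $x^{-1}y\in B^3$, for any choice of the representatives.
Setting $w_i=[x_i,s_i]$, we deduce from \eqref{eq:far} that
\begin{equation}\label{eq:dist}
\text{$w_i$ and $w_{i+n}$ are at distance at least three in $\hat S$.}
\end{equation}

Define a homomorphism
\[
\theta\colon C_S\rtimes Q\longrightarrow C_{\hat S}\rtimes\hat Q,\qquad
\theta(s)=[1,s]\,\bar s,\quad\theta(q)=q .
\]
The relations of $C_S$ are respected, because $\bar s$ fixes the vertex $[1,t]$
for $s\in\st(t)$, and the generators $[1,s]$ commute with one another. Moreover
$q\theta(s)q^{-1}=\theta(q(s))$. The composite of $\theta$ with the projection
to $\hat Q$ is the quotient map by $N$.

Let $T$ be a proper subset of $S$. The generators $[x,s]$ with $x\in\bar C_T$
and $s\in T$ commute with one another, and are permuted by $\bar C_T$. Together
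with $\bar C_T$ they generate a finite $2$-group containing $\theta(C_T)$. So
$\theta$ takes every proper parabolic subgroup to a finite $2$-group.

Next we show that the infinite word $w_1w_2\cdots$ is reduced. Suppose that
$w_i=w_j$ with $i<j$. Then $j>i+n$ by \eqref{eq:near}. So $w_{i+n}$ occurs
between the two letters, and it is not adjacent to $w_i$, by \eqref{eq:dist}.
Let $e$ be the order of $\bar u$. The sequence $w_i$ has period $e\ell$, and so
\[
v=\theta(u^e)=w_1w_2\cdots w_{e\ell}
\]
is a straight word in $C_{\hat S}$.

\medskip\noindent
\emph{The new stage.}
Let $Q'$ be the image of $D$ in $\hat Q$, and let $S'$ be the subgraph of
$\hat S$ induced on the union of the $Q'$-orbits of the $w_i$. A graph whose
complementary graph is disconnected has diameter at most two. So $S'$ is
irreducible, by \eqref{eq:dist}. The retraction $C_{\hat S}\to C_{S'}$ is
$Q'$-equivariant, and extends to a homomorphism
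$\rho\colon C_{\hat S}\rtimes Q'\to C_{S'}\rtimes Q'$. Let $\alpha$ be the
restriction of $\rho\theta$ to $D$, and let $D'=\alpha(D)$. Then $D'$ maps onto
$Q'$, and $\alpha(u^e)=v$.

For each $q\in Q'$, conjugating $v$ by an element of $D'$ lying over $q$ shows
that $D'$ contains a $C_{S'}$-conjugate of the straight word $q(v)$. Every
vertex of $S'$ is a letter of one of these words. By Lemma~\ref{lem:words}(i),
the group $D'\cap C_{S'}$ lies in no proper parabolic subgroup. By
Lemma~\ref{lem:words}(iii), it contains a full element. Hence $(S',Q',D')$ is a
stage.

Property (a) follows from the corresponding property of $\theta$. The kernel in
(b) is $D\cap N$. It does not contain $u$, because
$\bar u^{\,n/\ell}=x_1^{-1}x_{1+n}\ne1$ by \eqref{eq:far}.
\end{proof}

\begin{lemma}\label{lem:limit}
For every $r\ge2$ there is a group $\Gamma_r=\langle g_1,\dots,g_r\rangle$ that
satisfies the hypotheses of Lemma~\ref{lem:simplex} and has
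$\hd_{\bZ[1/2]}\Gamma_r\le1$.
\end{lemma}

\begin{proof}
Let $S_0$ have $r$ vertices and no edges, and put $Q_0=1$ and $D_0=C_{S_0}$.
This is a stage. Repeated use of Lemma~\ref{lem:step} gives stages
$(S_j,Q_j,D_j)$ and surjections $D_0\to D_1\to\cdots$. Let $\Gamma=\Gamma_r$ be
the direct limit, and let $g_1,\dots,g_r$ be the images of the vertices of
$S_0$. By (a), every proper subset of these generates a finite group.

By (b), the projection $D_j\to Q_j$ factors as $D_j\to D_{j+1}\to Q_{j+1}\to
Q_j$, and $|Q_{j+1}|>|Q_j|$. So there are compatible surjections
$\Gamma\to Q_j$. Again by (b), the abelianisation $D_0\to V=(\bZ/2)^r$ factors
through $Q_1$. This gives $\pi\colon\Gamma\to V$, taking the $g_i$ to a basis.
For $j\ge1$, the $2$-group $Q_j$ is generated by $r$ elements, so $V$ is its
Frattini quotient. A subgroup of $\Gamma$ that maps onto $V$ therefore maps
onto every $Q_j$, and is infinite.

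It remains to prove that $H_n(\Gamma,M)=0$ when $n\ge2$ and $M$ is a
$\bZ[1/2]\Gamma$-module. Since homology commutes with direct limits, it is
enough to show that $H_n(D_j,M)\to H_n(\Gamma,M)$ is zero for each $j$. Write
$S=S_j$ and $K=D_j\cap C_S$. The index of $K$ in $D_j$ is a power of two, so
$H_n(K,M)\to H_n(D_j,M)$ is surjective, by transfer.

Choose $s\in S$. The group $K$ acts on the Bass--Serre tree $Y$ of the
decomposition
\[
C_S=C_{S\setminus\{s\}}*_{C_{\lk(s)}}C_{\st(s)} .
\]
By (a), the image in $\Gamma$ of each vertex stabiliser $K_y$ is a finite
$2$-group. Let $K_0$ be the subgroup generated by the kernels of all the maps
$K_y\to\Gamma$. It is normal in $K$, and since it is generated by elements that
fix vertices, $Y/K_0$ is a tree~\cite[I.5.4]{Se}. The group $K/K_0$ acts on this
tree, with finite $2$-groups as stabilisers. Therefore $H_n(K/K_0,M)=0$. As
$K\to\Gamma$ factors through $K/K_0$, the map $H_n(K,M)\to H_n(\Gamma,M)$ is
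zero, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be the free product of the groups $\Gamma_r$ for $r\ge2$. It is
countable, and $\hd_{\bZ[1/2]}\Gamma\le1$. The construction of Higman, Neumann
and Neumann embeds $\Gamma$ in a two-generator group $W$, which is an HNN
extension of $\Gamma*\bZ*\bZ$ with free associated
subgroups~\cite[Theorem~IV.3.1]{LS}. The Mayer--Vietoris sequence gives
$\hd_{\bZ[1/2]}W\le2$. Write $W=F/R$ with $F$ free of rank two, and set
\[
G=F/[R,R]R^2 .
\]
Part (i) is Theorem~\ref{thm:ext}(ii), with $p=2$ and $d=2$.

For part (ii), fix $r$. Lift the generators $g_i$ of $\Gamma_r\le W$ to
elements $\tilde g_i$ of $G$, and let $H$ be the subgroup that they generate. A
proper subset of the $\tilde g_i$ generates a group with finite image in $W$.
The kernel of this map is finitely generated and elementary abelian, so the
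group is finite. No finite subgroup of $H$ maps onto $(\bZ/2)^r$ under
$H\to\Gamma_r\to(\bZ/2)^r$, since no finite subgroup of $\Gamma_r$ does. By
Lemma~\ref{lem:simplex},
\[
\Fcd G\ge\Fcd H\ge r-1 .
\]
As $r$ is arbitrary, $\Fcd G=\infty$. The last assertion holds because the
cellular chain complex of any model for $\uE G$ is an $\fF$-split resolution of
$\bZ$ by $\fF$-projective modules.
\end{proof}

\begin{rk}
If finite generation is not required, we may take $W=\Gamma$ and $d=1$ in this
proof. The result is a countable group of type $\Phi$ with $\Gcd G\le2$ and
$\Fcd G=\infty$. The bound two is best possible, since a group with
$\Gcd G\le1$ acts on a tree with finite stabilisers~\cite{BDT}.
\end{rk}

\section{An application}\label{sec:app}

Theorem~\ref{thm:ext} also separates the two dimensions when both are finite.

\begin{theorem}\label{thm:gap}
For every $m\ge1$ there is a finitely generated group $G$, with a model for
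$\uE G$ of dimension at most $3m+1$, such that
\[
\Gcd G\le2m+1\qquad\text{and}\qquad3m\le\Fcd G\le3m+1 .
\]
\end{theorem}

\begin{proof}
We start from the example of Bestvina and Mess~\cite{BM}. Let $S$ be the
$1$-skeleton of a flag triangulation of the real projective plane, and let
$E=[C_S,C_S]$. Then $E$ has a finite three dimensional classifying space, and
$H^3(E,\bZ E)\cong\bZ/2$; see~\cite[\S8.5]{D}. For every module $N$ we have
$H^3(E,N)\cong H^3(E,\bZ E)\otimes_{\bZ E}N$. So $\cd_{\bZ[1/2]}E\le2$ and
$H^3(E,\bF_2E)\ne0$. By the K\"unneth theorem, the torsion-free group $W=E^m$
has $\cd_{\bZ[1/2]}W\le2m$ and $\cd_\bZ W=3m$.

Write $W=F/R$ with $F$ finitely generated, and define $G$ and $L$ by
\eqref{eq:ext} with $p=2$. By Theorem~\ref{thm:ext}, $\Gcd G\le2m+1$.

The universal cover of a $3m$-dimensional classifying space for $W$ is a
classifying space for $G$ with respect to the family of subgroups of $L$. This
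family contains the finite subgroups of $G$. Its members are countable and
locally finite, so they have classifying spaces for proper actions of dimension
at most one. By \cite[Proposition~5.1]{LW}, the sum $3m+1$ of these dimensions
bounds the dimension of a model for $\uE G$. In particular $\Fcd G\le3m+1$.

For the lower bound, consider the complex of coinvariants $C_*(X(G))_L$. Its
terms are free $\bZ W$-modules, because all stabilisers lie in $L$. It is the
direct limit of the complexes $C_*(X(G))_A$ over the finite subgroups $A$ of
$L$. Each of these is a resolution of $\bZ$, since the augmented complex of
$X(G)$ splits over $A$. Hence $C_*(X(G))_L$ is a free resolution of $\bZ$ over
$\bZ W$. By Lemma~\ref{lem:short}, it is chain homotopy equivalent to a complex
that vanishes in degrees greater than $\Fcd G$. It follows that
$\Fcd G\ge\cd_\bZ W=3m$.
\end{proof}

\begin{rk}
The last paragraph shows that $\Fcd G\ge\cd_\bZ W$ for any torsion-free group
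$W$ in \eqref{eq:ext}, and any prime $p$. Take $W=\bZ\wr\bZ$, with $F$ of rank
two. Then $G$ is a two-generator soluble group with $\Fcd G=\infty$, although
by Theorem~\ref{thm:ext}(i) every $\bF_pG$-module that is projective over the
finite subgroups has projective dimension at most two. So with coefficients in
$\bF_p$, the analogue of Talelli's conjecture already fails for soluble groups.
With coefficients in $\bZ$, no countable soluble group is a counterexample,
by~\cite{FN}.
\end{rk}

\begin{thebibliography}{99}

\bibitem{A} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by
I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{ABJLMS} G.~Arzhantseva, M.~R. Bridson, T.~Januszkiewicz, I.~J. Leary,
A.~Minasyan and J.~\'Swi\c{a}tkowski, \emph{Infinite groups with fixed point
properties}, Geom. Topol. \textbf{13} (2009), 1229--1263.

\bibitem{BDT} A.~Bahlekeh, F.~Dembegioti and O.~Talelli, \emph{Gorenstein
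dimension and proper actions}, Bull. London Math. Soc. \textbf{41} (2009),
859--871.

\bibitem{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved
groups}, J. Amer. Math. Soc. \textbf{4} (1991), 469--481.

\bibitem{Br} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in
Mathematics, vol.~87, Springer, 1982.

\bibitem{CM} P.-E. Caprace and T.~Marquis, \emph{Open subgroups of locally
compact Kac--Moody groups}, Math. Z. \textbf{274} (2013), 291--313.

\bibitem{CK} J.~Cornick and P.~H. Kropholler, \emph{On complete resolutions},
Topology Appl. \textbf{78} (1997), 235--250.

\bibitem{D} M.~W. Davis, \emph{The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{DK} G.~Duchamp and D.~Krob, \emph{The lower central series of the free
partially commutative group}, Semigroup Forum \textbf{45} (1992), 385--394.

\bibitem{FN} R.~J. Flores and B.~E.~A. Nucinkis, \emph{On Bredon homology of
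elementary amenable groups}, Proc. Amer. Math. Soc. \textbf{135} (2007), 5--11.

\bibitem{Ga} G.~Gandini, \emph{Cohomological invariants and the classifying
space for proper actions}, Groups Geom. Dyn. \textbf{6} (2012), 659--675.

\bibitem{GP} J.~O. G\'omez and L.~Pol, \emph{Descent and finite permutation
resolutions for discrete groups}, preprint, 2026, arXiv:2605.31384.

\bibitem{Gr} K.~W. Gruenberg, \emph{Resolutions by relations}, J. London Math.
Soc. \textbf{35} (1960), 481--494.

\bibitem{HW} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom.
Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{KM} P.~H. Kropholler and G.~Mislin, \emph{Groups acting on finite
dimensional spaces with finite stabilizers}, Comment. Math. Helv. \textbf{73}
(1998), 122--136.

\bibitem{KT} P.~H. Kropholler and O.~Talelli, \emph{On a property of
fundamental groups of graphs of finite groups}, J. Pure Appl. Algebra
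\textbf{74} (1991), 57--59.

\bibitem{LW} W.~L\"uck and M.~Weiermann, \emph{On the classifying space of the
family of virtually cyclic subgroups}, Pure Appl. Math. Q. \textbf{8} (2012),
497--555.

\bibitem{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory},
Springer, 1977.

\bibitem{MN} C.~Mart\'{\i}nez-P\'erez and B.~E.~A. Nucinkis,
\emph{Cohomological dimension of Mackey functors for infinite groups}, J.
London Math. Soc. (2) \textbf{74} (2006), 379--396.

\bibitem{MO} A.~Minasyan and D.~Osin, \emph{Acylindrical hyperbolicity of
groups acting on trees}, Math. Ann. \textbf{362} (2015), 1055--1105.

\bibitem{N1} B.~E.~A. Nucinkis, \emph{Cohomology relative to a $G$-set and
finiteness conditions}, Topology Appl. \textbf{92} (1999), 153--171.

\bibitem{N2} B.~E.~A. Nucinkis, \emph{Is there an easy algebraic
characterisation of universal proper $G$-spaces?}, Manuscripta Math.
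\textbf{102} (2000), 335--345.

\bibitem{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Si} D.~Simson, \emph{A remark on projective dimension of flat
modules}, Math. Ann. \textbf{209} (1974), 181--182.

\bibitem{SJG} S.~St.~John-Green, \emph{On the Gorenstein and
$\fF$-cohomological dimensions}, Bull. London Math. Soc. \textbf{46} (2014),
747--760.

\bibitem{T} O.~Talelli, \emph{On groups of type $\Phi$}, Arch. Math. (Basel)
\textbf{89} (2007), 24--32.

\end{thebibliography}

\end{document}
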